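\documentclass[12pt]{amsart}
\usepackage{amsthm,amsfonts,amssymb}

\newcommand\PP{\mathbb{P}}
\newcommand\OO{\mathcal{O}}
\newcommand\VV{\mathcal{V}}
\newcommand\End{\mathcal{E}nd\,}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\Ext{\operatorname{Ext}}
\newcommand\im{\operatorname{im}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[Instanton bundles with large $c_2$]{Moduli of mathematical instanton vector bundles with large $c_2$ on projective space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $I_n$ be the moduli space of rank-2 mathematical instanton bundles with $c_2=n$ on $\PP^3$. Published theorems of Tikhomirov (2012, 2013) and of Jardim and Verbitsky (2014) assert that $I_n$ is irreducible and smooth of dimension $8n-3$. We show that the assertions on dimension and irreducibility fail for all large $n$, and we find the true order of growth of the dimension: it lies between two positive multiples of $n^{3/2}$. We also show that, outside a set of $n$ of arbitrarily small density, the number of irreducible components of $I_n$ grows at least linearly.

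Bibliography: 23 items.
\end{abstract}

\maketitle

\section{Introduction}

An {\it $n$-instanton} is a rank-2 vector bundle $F$ on $\PP^3$ with
$$
c_1(F)=0,\qquad c_2(F)=n\ge1,\qquad h^0(F)=h^1(F(-2))=0 .
$$
These bundles are stable and form an open subscheme $I_n$ of the Gieseker--Maruyama moduli scheme. It has a component of the expected dimension $8n-3$, containing the t'Hooft bundles.

For $n=1,2,3,4,5$ the irreducibility of $I_n$ was proved in \cite{B1}, \cite{H}, \cite{ES}, \cite{B2}, \cite{CTT}. The main theorem of Tikhomirov's paper \cite{T1} states that $I_n$ is integral of dimension $8n-3$ for all odd $n$, and \cite{T2} treats even $n$. Jardim and Verbitsky \cite{JV} state that $I_n$ is smooth of dimension $8n-3$ for all $n$. Irreducibility is also claimed in \cite{HT}. On the other hand, Hauzer and Langer \cite{HaL} found reducible moduli spaces of perverse instantons, which are complexes rather than bundles.

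We prove the following two results. The dimension of a scheme is the maximum of the dimensions of its components.

\begin{theorem}\label{main1}
There is a constant $c>0$ such that
$$
c\,n^{3/2}\le\dim I_n\le 59\,n^{3/2}\qquad\text{for all } n\ge1 .
$$
The upper bound also holds for every Zariski tangent space of $I_n$.
\end{theorem}

In particular $I_n$ is reducible for all large $n$, odd or even.

\begin{theorem}\label{main2}
For every $\varepsilon>0$ there is $c_\varepsilon>0$ with the following property. For all $n$ outside a set of upper density at most $\varepsilon$, the scheme $I_n$ has at least $c_\varepsilon n$ irreducible components of pairwise different dimensions.
\end{theorem}

These theorems contradict the statements of \cite{T1}, \cite{T2}, \cite{JV} and \cite{HT} quoted above. We use nothing from those papers and do not attempt to locate the faulty steps in them. The contradiction already follows from Proposition \ref{Fm}, whose proof uses only Lemma \ref{criterion} and standard facts. We do not find the first $n$ for which $I_n$ is reducible, and we have not been able to remove the exceptional set in Theorem \ref{main2}.

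The paper is organized as follows. Section \ref{general} contains generalities, including a bound for the dimension of a component of $I_n$ in terms of a degeneration. Section \ref{upper} proves the upper bound in Theorem \ref{main1} by means of the Kawamata--Viehweg vanishing theorem.

In section \ref{examples} we construct instantons $F_m$ with $c_2=O(m^2)$ and with at least a constant times $m^3$ moduli. They are obtained from one bundle on $Y=(\PP^1)^3$ by pulling back under the $m$-th power map and descending to $\PP^3=Y/\mathfrak S_3$. Direct images from $Y$ were used to build bundles with prescribed cohomology by Eisenbud and Schreyer \cite{EiS}. Instantons on $Y$ were studied in \cite{AM}, and instantons on $\PP^3$ invariant under the corresponding action of $SL_2$ in \cite{F}.

Section \ref{link} relates instantons on $\PP^3$ and on $Y$ through a common blow-up and completes the proof of Theorem \ref{main1}. In section \ref{count} we reduce Theorem \ref{main2} to Proposition \ref{Ma}. The degenerations used there are versions of the elementary transformations along curves of \cite{JMT}. Proposition \ref{Ma} is proved in section \ref{curves} by the Koll\'ar--Miyaoka--Mori method of smoothing unions of free rational curves. The Appendix proves a result on the jumping lines of $F_m$.

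\section{Notation and conventions}

We work over $\mathbb C$. Since $I_n$ is defined over $\mathbb Q$, both theorems then hold over every algebraically closed field of characteristic 0.

A sheaf or complex is {\it acyclic} if all its (hyper)cohomology groups vanish. Fibres of a family of complexes are derived fibres. For an $n$-instanton $F$ we put $\delta(F)=\dim_{[F]}I_n$. For a bundle $\VV$ on a smooth projective variety, $d(\VV)$ is the dimension at $\VV$ of the stack of vector bundles. Both functions are upper semicontinuous, and $d(F)=\delta(F)-1$ for an instanton $F$.

A bundle $\OO(a)\oplus\OO(b)$ on $\PP^1$ has {\it type} $(a,b)$. If the type is $(j,-j)$ with $j\ge0$, we call $j$ the {\it jump}. We write $J_2(F)$ for the closed set of lines in $\PP^3$ on which $F$ has jump at least 2.

Throughout, $Y=\PP^1\times\PP^1\times\PP^1$ has coordinates $x_i=(u_i:v_i)$ and basic divisor classes $h_1,h_2,h_3$. We put $H=h_1+h_2+h_3$, so that $K_Y=-2H$. The small diagonal is $\Delta\subset Y$. An {\it $i$-line} is a curve in $Y$ along which only $x_i$ varies.

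\section{Some generalities on instantons. Degenerations}\label{general}

We use the following standard properties of an $n$-instanton $F$ (see \cite{OSS}, \cite{CTT}). The bundle $F(-2)$ is acyclic, $h^1(F(k))=0$ for $k\le-2$, and
$$
\chi(F(k))=2\binom{k+3}{3}-n(k+2),\qquad h^1(F(-1))=n .
$$
Also $F$ is trivial on a general line. The restriction sequence of any surface $S\subset\PP^3$ gives
\begin{equation}\label{nosections}
H^0(F|_S(k))=0,\qquad k\le-1 .
\end{equation}

\begin{lemma}\label{criterion}
Let $F$ be a rank-2 bundle on $\PP^3$ with $c_1=0$ which is not a sum of line bundles. If $F(-2)$ is acyclic, then $F$ is an instanton.
\end{lemma}

\begin{proof}
Suppose $h^0(F)\ne0$, and take the largest $k\ge0$ such that $F(-k)$ has a nonzero section. Its zero scheme $Z$ is a curve, nonempty because $F$ does not split. The sequence
$$
0\to\OO(k-2)\to F(-2)\to\mathcal I_Z(-k-2)\to0
$$
gives $h^2(\mathcal I_Z(-k-2))=0$, hence $h^1(\OO_Z(-k-2))=0$. The same vanishing then holds on an integral component $Z'$ of $Z$. This is impossible, since $\chi(\OO_{Z'}(-k-2))<0$. So $F$ is stable, and therefore $c_2(F)\ge1$.
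\end{proof}

\begin{lemma}\label{degeneration}
Let $B$ be an irreducible variety, $0\in B$, and let $\mathcal F$ be a perfect complex on $\PP^3\times B$ whose general fibre $\mathcal F_t$ is an instanton. Suppose that $\mathcal F_0$ is an extension, in either order, of an instanton $F$ and of $T[-1]$, where $T$ is a 1-dimensional sheaf of multiplicity $e$ with $T(-2)$ acyclic. Then, for general $t$,
$$
\delta(\mathcal F_t)\le\delta(F)+2h^0(F\otimes T)+20e^2 .
$$
\end{lemma}

\begin{proof}
Consider linear complexes
$$
\OO(-1)^{v_1}\to\OO^{v_2}\to\OO(1)^{v_3}
$$
in degrees $-1,0,1$. Those with dimension vector $v$ form an affine scheme $R(v)$, acted on by $G(v)=\prod GL(v_i)$. By Beilinson's theorem, an object $\mathcal K$ of the derived category is a linear complex if and only if $\mathcal K(-2)$ is acyclic and $\mathcal K\otimes\Omega^i(i-1)$ has cohomology only in degree 1 for $i=0,1,2$. These conditions are open and stable under extensions. They hold for $F$, with some vector $v'$. They hold for $T[-1]$, with $v''=(e,2e,e)$, because $T(-1)$ is 0-regular.

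By the relative form of Beilinson's theorem, $\mathcal F$ is given near $0$ by a morphism to $R(v)$, where $v=v'+v''$. The Ext groups between linear complexes are computed by the ordinary Hom complex, since there are no higher Ext groups among $\OO(-1),\OO,\OO(1)$. So $\mathcal F_0$ is block triangular, and its orbit closure contains the point $x=F\oplus T[-1]$. Hence
$$
\delta(\mathcal F_t)-1\le\dim_xR(v)-\dim G(v).
$$

Let $\mathbb C^*\subset G(v)$ act by scaling the second summand. Its fixed scheme is $R(v')\times R(v'')$. Near $x$ it is cut out in $R(v)$ by as many equations as the dimension of the off-diagonal part of $T_xR(v)$. That part consists of the 1-cocycles of the two mixed Hom complexes, so its dimension is at most
$$
\dim\Ext^1(F,T[-1])+\dim\Ext^1(T[-1],F)+\dim G(v)-\dim G(v')-\dim G(v'').
$$
The first term is $h^0(F\otimes T)$. By Serre duality the second is
$$
h^1(F\otimes T(-4))=h^0(F\otimes T(-4))+4e\le h^0(F\otimes T)+4e .
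$$
Finally $\dim_FR(v')-\dim G(v')=\delta(F)-1$ and $\dim R(v'')\le16e^2$.
\end{proof}

\section{The upper bound for the tangent spaces of $I_n$}\label{upper}

In this section $F$ is an arbitrary $n$-instanton.

\begin{lemma}\label{higgs}
If $S\subset\PP^3$ is an integral surface of degree $s$, then $H^0(\End F|_S(-k))=0$ for $k\ge2s-1$.
\end{lemma}

\begin{proof}
Let $\varphi$ be a nonzero section. Its trace and determinant vanish, so it is nilpotent of generic rank one. On a suitable resolution $\rho:\widetilde S\to S$ its kernel is a line subbundle $L\subset\rho^*F$, and $\varphi$ induces a nonzero map $L^{-1}\to L(-k)$. Thus $2L\sim kh+D$, where $h$ is the hyperplane class and $D\ge0$. Blowing up further, we may assume that $D$ has simple normal crossing support.

Put $L'=L-\lfloor D/2\rfloor\equiv\frac k2h+\{D/2\}$. By the Kawamata--Viehweg theorem \cite[Theorem 9.1.18]{L}, the line bundle $K_{\widetilde S}+L'-ih$ has no higher cohomology for $i<k/2$. Since $\rho_*\omega_{\widetilde S}\subset\OO_S(s-4)$, its sections embed in $H^0(F|_S(s-4-i))$. By \eqref{nosections} this group vanishes for $i\ge s-3$.

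So $\chi(K_{\widetilde S}+L'-ih)=0$ for $i=s-3,s-2,s-1$. But this is a quadratic polynomial in $i$ with leading coefficient $s/2$, a contradiction.
\end{proof}

\begin{proposition}\label{upperbound}
$h^1(\End F)\le59\,n^{3/2}$.
\end{proposition}

\begin{proof}
Let $t$ be the least positive integer with $(t+2)^2-1>6n$. Then $t\le\sqrt{6n}$ and
$$
h^0(F(t))\ge\chi(F(t))>\binom{t+3}{3}.
$$
A saturated rank-1 subsheaf of $F(t)$ is $\OO(k)$ with $k<t$, so it cannot contain all these sections. Hence there is a map $\OO(-t)^2\to F$ whose determinant is a nonzero form $P$ of degree $2t$. By means of the adjugate map, multiplication by $P$ factors as $F\to\OO(t)^2\to F(2t)$. So on $H^1(\End F(-j))$ it factors through $H^1(F(t-j))^2$, and it is zero for $j\ge t+2$.

Let $j\ge t+2$ and $0\ne\eta\in H^1(\End F(-j))$. Multiply $\eta$ successively by the irreducible factors of $P$. We reach a nonzero class in some $H^1(\End F(-j'))$ which is killed by an irreducible form of degree $s\le2t$, with $j'\ge j-2t+s$. This class comes from $H^0(\End F|_S(s-j'))$, where $S$ is the surface defined by that form. Lemma \ref{higgs} gives
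$$
j-2t\le j'-s\le2s-2\le4t-2 .
$$
Thus $H^1(\End F(-j))=0$ for $j\ge6t-1$.

Now let $\Pi$ be a plane containing a line on which $F$ is trivial. Then $\End F|_\Pi(-1)$ has $h^0=h^2=0$, so $h^1=4n$ by Riemann--Roch. The restriction sequences of the line give $h^1(\End F|_\Pi(-j))\le4n$ for all $j\ge0$. The restriction sequences of $\Pi$ then give
$$
h^1(\End F)\le\sum_{j=0}^{6t-2}h^1(\End F|_\Pi(-j))\le24nt\le24\sqrt6\,n^{3/2}.\qedhere
$$
\end{proof}

\section{The bundles $F_m$}\label{examples}

\subsection{A bundle $E_0$ on $Y$}
For $(i,j,k)$ a cyclic permutation of $(1,2,3)$, put $g_i=u_jv_k-u_kv_j$ and $D_i=\{g_i=0\}$. Define
$$
E_0=\ker\Big(\bigoplus_{i=1}^3\OO(2h_i)\xrightarrow{(g_1^2,\,g_2^2,\,g_3^2)}\OO(2H)\Big).
$$
In affine coordinates $g_1+g_2+g_3=0$, so the image of this map is $\mathcal I_\Delta^2(2H)$, which has projective dimension 1. Hence $E_0$ is a rank-2 bundle with trivial determinant.

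The projection of $E_0$ to the third summand has image $\mathcal I_\Delta(2h_3)$, because $(g_1^2,g_2^2):g_3^2=(g_1,g_2)$. We obtain an exact sequence
\begin{equation}\label{serre}
0\to\OO(-2h_3)\xrightarrow{\ s\ }E_0\to\mathcal I_\Delta(2h_3)\to0,\qquad s=(g_2^2,-g_1^2,0).
\end{equation}
So $s$ has zero scheme $\Delta$, and $c_2(E_0)=[\Delta]$. The sheaves $\OO(\pm2h_3-H)$ and $\OO_\Delta(2h_3-H)=\OO_{\PP^1}(-1)$ are acyclic. Therefore {\it $E_0(-H)$ is acyclic}.

The bundle $E_0$ is equivariant for the diagonal $SL_2$ and for the symmetric group $\mathfrak S_3$. We use the permutation action of $\mathfrak S_3$ {\it twisted by the sign character}. Then $s$ is invariant under $\tau=(12)$. At a point of $D_3\smallsetminus\Delta$ the fibre of $E_0$ is spanned by $(1,-1,0)$ and $(0,0,1)$, on which $\tau$ acts by $+1$ and $-1$ respectively. So $E_0|_{D_3}$ is a sum $L\oplus L^{-1}$ of two eigenbundles, with $-L^2=\Delta\cdot D_3=2$.

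\begin{lemma}\label{U}
The space $U=H^1(\End E_0(-H))$ is nonzero, and $H^2(\End E_0(-H))\simeq U^\vee$ as $SL_2$-modules.
\end{lemma}

\begin{proof}
The second assertion is Serre duality. The bundle $\End E_0(-H)\simeq E_0\otimes E_0(-H)$ embeds in $\bigoplus_{i,j}\OO(2h_i+2h_j-H)$. So its $H^0$ vanishes, and by duality so does its $H^3$.

The fixed locus of $\tau$ is $D_3$. By the holomorphic Lefschetz formula \cite{AS}, the alternating trace of $\tau$ on the cohomology of $\End E_0(-H)$ is
$$
\int_{D_3}\frac{(2-e^{2L}-e^{-2L})\,e^{-H}\operatorname{td}(D_3)}{1+e^{-D_3}}=-2L^2=4 .
$$
Hence $H^1$ and $H^2$ cannot both vanish.
\end{proof}

\subsection{Pullback and descent}
Let $f:Y\to Y$ be given by $(u_i:v_i)\mapsto(u_i^m:v_i^m)$. On each factor the direct image of $\OO(-1)$ is $\OO(-1)^m$, and that of $\OO$ is $\OO\oplus\OO(-1)^{m-1}$. The first formula shows that
$$
\VV=(f^*E_0)(-H)
$$
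is acyclic. The second gives an equivariant decomposition
\begin{equation}\label{push}
f_*\OO_Y=(\OO(-H)\otimes R)\oplus\mathcal R' .
\end{equation}
Here $R$ is spanned by the monomials $\prod u_i^{\alpha_i}v_i^{m-\alpha_i}$ with $0<\alpha_i<m$, and $\mathcal R'$ is a sum of $O(m^2)$ copies of the line bundles $\OO$, $\OO(-h_i)$, $\OO(-h_i-h_j)$.

Let $p:Y\to Y/\mathfrak S_3=\PP^3$ be the quotient map. We linearize $\OO(H)$ as $p^*\OO(1)$ and define
$$
F_m=(p_*\VV)^{\mathfrak S_3}(2).
$$

\begin{proposition}\label{Fm}
There are constants $c_0,K>0$ such that, for all large $m$, the sheaf $F_m$ is an instanton with $c_2(F_m)\le Km^2$ and $\delta(F_m)\ge c_0m^3$.
\end{proposition}

\begin{proof}
1) The map $p$ is finite and flat, and $F_m(-2)$ is a direct summand of $p_*\VV$. So $F_m(-2)$ is locally free of rank 2 and acyclic. The natural map
\begin{equation}\label{mu}
\mu:p^*F_m(-2)\to\VV
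\end{equation}
is an isomorphism outside $D_1\cup D_2\cup D_3$. Near a general point of $D_3$ choose a frame $e_+,e_-$ of $\VV$ consisting of eigenvectors of $\tau$. The image of $\mu$ is generated by $e_+$ and $g_3e_-$. Hence $\det\mu=g:=g_1g_2g_3$ up to a scalar. Since $g$ is a section of $\OO(2H)$, we get $c_1(F_m)=0$.

2) By \eqref{push}, for $q=1,2$,
$$
H^q(\End\VV)=\big(H^q(\End E_0(-H))\otimes R\big)\oplus H^q_{\rm rest},\qquad\dim H^q_{\rm rest}=O(m^2).
$$
Let $\mathbb C^*$ act on the source of $f$ with weight $1$ on each $u_i$ and weight $-1$ on each $v_i$. It acts on the target through its $m$-th power. Let $U_w$ be the highest weight space of the $SL_2$-module $U$, so $w\ge0$. All weights of $U^\vee\otimes R$ are less than $mw+3m$.

Let $R_+\subset R$ be spanned by the monomials with all $\alpha_i>3m/4$, and put
$$
W=(U_w\otimes R_+)^{\mathfrak S_3}\subset H^1(\End\VV).
$$
All weights of $W$ exceed $mw+3m/2$. Each free $\mathfrak S_3$-orbit of monomials contributes $\dim U_w\ge1$ to $\dim W$. So $\dim W\ge m^3/384-O(m^2)$.

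Form the Kuranishi map $\Phi:H^1(\End\VV)\to H^2(\End\VV)$, defined near $0$, using metrics invariant under $\mathfrak S_3\times U(1)$ (see \cite[Ch.~VII]{Kob}). It is equivariant and has no constant or linear term. A sum of two or more weights of $W$ exceeds $mw+3m$. Therefore the component of $\Phi|_W$ in $U^\vee\otimes R$ vanishes identically. Thus $W_0=W\cap\Phi^{-1}(0)$ is defined in $W$ by $O(m^2)$ equations, and
$$
\dim_0W_0\ge m^3/384-O(m^2).
$$

3) The germ $W_0$ carries a family of $\mathfrak S_3$-equivariant deformations of $\VV$. Taking invariant direct images gives a deformation of $F_m$. Its Kodaira--Spencer map is a restriction of the map
$$
\theta:H^1(\End\VV)^{\mathfrak S_3}\to H^1(\End F_m)
$$
induced by $(p_*\End\VV)^{\mathfrak S_3}\to\End F_m$. The rule $a\mapsto\mu\circ p^*a\circ\operatorname{adj}\mu$ defines a map $\End F_m\to p_*\End\VV(2H)$, and the composition of these two maps of sheaves is multiplication by $g$. Hence
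$$
\dim\ker\theta\le h^0(\End\VV(2H)|_{\{g=0\}})\le\sum_ih^0(\End\VV(2H)|_{D_i})=O(m^2).
$$
The last estimate holds because, on the surface $D_i$, the bundle $\End\VV$ embeds in $\bigoplus_{j,k}\OO(2mh_j+2mh_k)$.

So the map from $W_0$ to the versal deformation space of $F_m$ has central fibre of dimension $O(m^2)$. That space therefore has dimension at least $m^3/384-O(m^2)$.

In particular, for large $m$ the bundle $F_m$ does not split, and it is an instanton by Lemma \ref{criterion}. Finally,
$$
c_2(F_m)=h^1(F_m(-1))\le h^1(f^*E_0)=O(m^2)
$$
by \eqref{push}, since $E_0(-H)$ is acyclic.
\end{proof}

We need one more property of these bundles. Its proof is given in the Appendix.

\begin{lemma}\label{J2}
For large $m$ one has $\dim J_2(F_m)\le2$.
\end{lemma}

\section{Relation between instantons on $\PP^3$ and on $Y$. Proof of Theorem \ref{main1}}\label{link}

\subsection{Elementary transformations on a blow-up}
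Let $\rho$ be the blow-up of a smooth projective threefold along a disjoint union $Z$ of smooth rational curves $Z_i$. Let $\Sigma$ be the exceptional divisor and $f_i$ the class of a fibre over $Z_i$. For a rank-2 bundle $\VV$ and a surjection $q$ from $\VV|_Z$ onto a line bundle, put
\begin{equation}\label{hecke}
\VV_q=\ker(\rho^*\VV\to\rho^*\im q)\otimes\OO(\Sigma),\qquad
\beta_i=\deg\mathcal Hom(\ker q,\im q)|_{Z_i}.
\end{equation}

\begin{lemma}\label{blowup}
(i) $R\rho_*\VV_q=\VV$ and $\det\VV_q=(\rho^*\det\VV)(\Sigma)$.

(ii) The map $(\VV,q)\mapsto\VV_q$ identifies the stack of such pairs with the open stack of bundles having type $(0,-1)$ on all exceptional fibres.

(iii) $d(\VV)+\sum(\beta_i+1)\le d(\VV_q)\le d(\VV)+\sum\max(\beta_i+1,0)$.

(iv) $(4c_2-c_1^2)(\VV_q)=\rho^*(4c_2-c_1^2)(\VV)+2\sum\beta_if_i-\Sigma^2$.
\end{lemma}

\begin{proof}
There is an exact sequence
$$
0\to\rho^*\VV\to\VV_q\to\rho^*(\ker q)\otimes\OO_\Sigma(\Sigma)\to0 .
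$$
Its last term has degree $-1$ on the fibres. This gives (i), and taking Chern classes gives (iv). On a fibre, $\VV_q$ is an extension of $\OO(-1)$ by $\OO$, so it has type $(0,-1)$.

Conversely, a bundle of this type has on $\Sigma$ a canonical quotient line bundle of fibre degree $-1$. The kernel of the map onto this quotient is trivial on each fibre. A fibre has conormal bundle $\OO\oplus\OO(1)$, so by the theorem on formal functions the kernel is the pullback of a bundle $\VV$. Its map onto the line subbundle of fibre degree 0 gives $q$. Both constructions work in families, which proves (ii).

The stack of pairs is open in a relative Quot scheme over the stack of bundles. Its relative tangent and obstruction spaces are $H^0$ and $H^1$ of $\bigoplus\OO_{\PP^1}(\beta_i)$ \cite[\S2.2]{HL}. This gives (iii).
\end{proof}

Suppose a smooth rational curve meets $\Sigma$ transversally at a point. On this curve, passing from $\rho^*\VV$ to $\VV_q$ allows a simple pole in the {\it direction} $\ker q$ at that point. The effect on the type is as follows.

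\smallskip
$(*)$ {\it Type $(a,a)$ becomes $(a+1,a)$, the chosen direction being that of $\OO(a+1)$. Type $(a,b)$ with $a>b$ becomes $(a,b+1)$, unless the direction is that of $\OO(a)$, in which case it becomes $(a+1,b)$.}

\subsection{The threefold $X$}
Let $\sigma:X\to\PP^3$ be the blow-up of three skew lines $l_1,l_2,l_3$, with exceptional divisors $\Sigma_i$, and let $h$ be the hyperplane class. The lines meeting all three $l_i$, called {\it transversals}, sweep out a quadric. Its strict transform is $Q\sim2h-\sum\Sigma_i$.

The three pencils $|h-\Sigma_i|$ define a morphism $\pi:X\to Y$ which contracts the transversals. In suitable coordinates it is the blow-up of $\Delta$, with exceptional divisor $Q$ (this is the Fano threefold 4-6 of \cite{MM}). The fibres of $\Sigma_i\to l_i$ are the strict transforms of the $i$-lines meeting $\Delta$.

Suppose that a bundle on $X$ has both of the forms
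\begin{equation}\label{both}
F(-2)_{(q_1,q_2,q_3)}\simeq E(-H)_q ,
\end{equation}
with $F$ on $\PP^3$ and $E$ on $Y$. By Lemma \ref{blowup}(i), $\det F$ is trivial if and only if $\det E$ is, both conditions meaning that the bundle on $X$ has determinant $K_X$. Also $F(-2)$ is acyclic if and only if $E(-H)$ is.

Assume the determinants are trivial. Write $2b_i$ and $2b$ for the numbers $\beta$ attached to $q_i$ and $q$, and put $n=c_2(F)$, $n_i=c_2(E)h_i$. Intersect the two expressions given by Lemma \ref{blowup}(iv) with $h$ and with $h-\Sigma_i$. Using $h\Sigma_i^2=-1$, $\Sigma_i^3=-2$ and $\pi_*h=H$, we get $4\sum n_i+4b-1=4n+3$ and $4n_i+1=4n+4b_i+1$. That is,
\begin{equation}\label{numbers}
n=n_1+n_2+n_3+b-1,\qquad n_i=n+b_i .
\end{equation}

\begin{definition}
A rank-2 bundle $E$ on $Y$ is {\it tame} if $\det E\simeq\OO$, all $n_i\ge1$, $E(-H)$ is acyclic, and for each $i$ the bundle $E$ is trivial on a general $i$-line and has jump $\ge2$ on only finitely many $i$-lines. We then write $\Gamma(E)\subset\PP^1\times\PP^1$ for the set of 1-lines with nonzero jump.
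\end{definition}

\begin{proposition}\label{toP3}
Let $E$ be tame and $b\ge0$. Replace $E$ by a general translate under $PGL_2^3$. Then $E|_\Delta$ is trivial, and a general $q:E|_\Delta\to\OO_{\PP^1}(b)$ defines by \eqref{both} an $n$-instanton $F=F(E,q)$ with $n=\sum n_i+b-1$. It satisfies
$$
d(E)\le\delta(F)\le d(E)+8n .
$$
\end{proposition}

\begin{proof}
Translates of $\Delta$ degenerate to a general chain of a 1-line, a 2-line and a 3-line, on which $E$ is trivial. So after a general translation $E|_\Delta$ is trivial. Moreover, the $i$-lines meeting $\Delta$ then have jump at most 1, and only finitely many of them have jump 1.

A general $q$ is surjective and its kernel avoids the finitely many corresponding positive directions. By $(*)$, $E(-H)_q$ has type $(0,-1)$ on all exceptional fibres of $\sigma$. Lemma \ref{blowup}(ii) now gives $F$. It is an instanton by Lemma \ref{criterion}, since $n\ge2$.

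By \eqref{numbers}, $b\le n$ and $-n<b_i<0$. Apply Lemma \ref{blowup}(iii) to both sides of \eqref{both}:
$$
d(F)+\sum(2b_i+1)\le d(E)+2b+1\le d(F).
$$
The stated bounds follow.
\end{proof}

\begin{proposition}\label{toY}
Let $F$ be a $\nu$-instanton with $\dim J_2(F)\le2$. Replace $F$ by a general translate under $PGL_4$, and choose general surjections $q_i:F|_{l_i}\to\OO_{l_i}(1)$.

(i) These data define by \eqref{both} a tame bundle $E$ with $n_1=n_2=n_3=\nu+1$. The morphism of stacks $(F,q_1,q_2,q_3)\mapsto E$ is representable and quasi-finite, and $d(E)\ge\delta(F)$.

(ii) Let $c\in\PP^1$ be general. Vary $q_2,q_3$, keeping their values fixed at the two points where $l_2,l_3$ meet the plane $x_1=c$. Then $E|_{\{x_1=c\}}$ does not change. For any given curve $\Gamma\subset\PP^1\times\PP^1$, a general bundle $E'$ obtained in this way has $\Gamma(E')\cap\Gamma$ finite.
\end{proposition}

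\begin{proof}
By Kleiman's transversality theorem we may assume the following. The bundle $F$ is trivial on each $l_i$ and on a general transversal. No transversal lies in $J_2(F)$. Only finitely many lines of $J_2(F)$ meet two of the $l_i$. The directions $\ker q_i$ form a general isomorphism from $l_i$ to the projective line of directions in $F|_{l_i}\simeq\OO^2$.

(i) Consider a transversal on which $F$ is trivial. By $(*)$, the three modifications of $F(-2)$ give type $(0,-1)$ unless all three directions coincide. This is two conditions on $(q_1,q_2,q_3)$, and the transversals form a curve, so for general $q_i$ it never happens. On the finitely many transversals of jump 1, general directions also give type $(0,-1)$. Lemma \ref{blowup}(ii) now gives $E$.

Here $b_i=1$, so \eqref{numbers} gives $n_i=\nu+1$ and $b<0$. As $b<0$, forgetting $q$ is unramified. This gives the assertion on the morphism, and Lemma \ref{blowup}(iii) gives $d(E)\ge d(F)+9$.

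To compute the jumps, note that the composition of $\pi$ with the projection along 1-lines factors through the blow-up of $\PP^3$ along $l_2\cup l_3$. This blow-up is a $\PP^1$-bundle over $l_2\times l_3$ with fibres the lines $\overline{yz}$. By Lemma \ref{blowup}(i) and base change, the jump of $E$ on the 1-line corresponding to $(y,z)$ equals $h^1$ of the bundle obtained from $F(-2)|_{\overline{yz}}$ by the two modifications at $y$ and $z$.

If $F$ is trivial on $\overline{yz}$, this jump is at most 1, and it is 0 when the two directions differ. If $F$ has jump 1 on $\overline{yz}$, it is 0 when neither direction is the positive one. For general $q_2,q_3$ the latter holds at a general point of each curve of such lines. So the condition of tameness holds for 1-lines, and by symmetry for all $i$.

(ii) The restriction of the bundle \eqref{both} to $\pi^{-1}\{x_1=c\}$ depends on $q_2,q_3$ only through their values at the two points $y_c,z_c$. Its direct image is $E(-H)|_{\{x_1=c\}}$.

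Let $(y,z)$ be a general point of a component of $\Gamma$. If $y\ne y_c$ and $z\ne z_c$, both directions can be made general, and the jump becomes 0. If, say, the component is $\{y_c\}\times l_3$, then $F$ is trivial on $\overline{yz}$ because $c$ is general, and a general direction at $z$ gives jump 0. The family of pairs $(q_2,q_3)$ is irreducible, so a general pair works for all components at once.
\end{proof}

\subsection{Proof of Theorem \ref{main1}}
The upper bound is Proposition \ref{upperbound}. For large $n$ put $m=\lfloor\sqrt{(n-2)/3K}\rfloor$ and $\nu=c_2(F_m)$, so that $b=n-3\nu-2\ge0$. By Lemma \ref{J2}, Proposition \ref{toY} applies to $F_m$ and gives a tame bundle $E$. Proposition \ref{toP3} then gives an $n$-instanton $F$ with
$$
\delta(F)\ge d(E)\ge\delta(F_m)\ge c_0m^3 .
$$
This proves the lower bound for large $n$. Decreasing $c$ takes care of the remaining values. \qed

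\section{Families $M_a$. Proof of Theorem \ref{main2}}\label{count}

The following proposition is proved in section \ref{curves}.

\begin{proposition}\label{Ma}
For every $\Lambda>0$ there are an integer $\nu\ge1$, a constant $C$, and irreducible families $M_a$ $(a\ge1)$ of tame bundles with $(n_1,n_2,n_3)=(\nu+1)(1,a,a)$, such that the following holds. Put $\kappa=2\nu+2$, and let $E$ be a general member of $M_a$.

(i) The number $d_a=d(E)$ satisfies $d_a\ge\Lambda\kappa a-C$.

(ii) There are a smooth connected curve $B$, a point $0\in B$ and a perfect complex $\mathcal E$ on $Y\times B$ such that $\mathcal E_t$ belongs to $M_{a+1}$ for $t\ne0$, and there is a triangle $T[-1]\to\mathcal E_0\to E$. Here $T$ is a 1-dimensional sheaf, $T(-H)$ is acyclic, and $h^0(E\otimes T(2H))\le C$.
\end{proposition}

For $a\ge1$ and $b\ge0$, consider the triples consisting of a member of $M_a$, a translate $E$ of it which is trivial on $\Delta$, and a map $q:E|_\Delta\to\OO_{\PP^1}(b)$. They form an irreducible space. On a dense open subset the instanton $F(E,q)$ is defined, and it has
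$$
c_2=\kappa a+b+\nu .
$$
Let $\delta(a,b)$ be the general value of $\delta(F(E,q))$. It is also the least value.

\begin{lemma}\label{steps}
There is a constant $A>0$, independent of $a$ and $b$, such that
$$
\delta(a,b+1)\le\delta(a,b)+28,\qquad\delta(a+1,b)\le\delta(a,b)+A .
$$
\end{lemma}

\begin{proof}
Replace the kernel in \eqref{hecke} by the shifted cone. The formula then makes sense, in families, for a perfect complex which is locally free near $\Delta$ and for a map $q$ which need not be surjective. Applying $R\sigma_*$ and twisting by $\OO(2)$ extends $F(E,q)$ to a family of perfect complexes. Let $(E,q)$ be general for the indices $(a,b)$, and put $F=F(E,q)$.

For the first inequality, multiply $q$ by a linear form on $\Delta$. This gives a point $q_0$ of the space of maps $E|_\Delta\to\OO_{\PP^1}(b+1)$. There is a triangle
$$
F\to F(E,q_0)\to\OO_l(1)[-1],
$$
where $l$ is the transversal over the zero of the linear form. Three modifications turn $F(-2)|_l$ into a bundle of type $(0,-1)$, so $F$ has jump at most 2 on $l$. Thus $h^0(F|_l(1))=4$, and Lemma \ref{degeneration} applies with $e=1$.

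For the second inequality, use the complex $\mathcal E$ of Proposition \ref{Ma}(ii), and let $t$, the translation and $q$ vary. The base is irreducible, and its general point gives an instanton of the family with indices $(a+1,b)$. Since the initial translation is general, the support of $T$ misses $\Delta$ and has no component in any $\pi(\Sigma_i)$. We regard $T$ as a sheaf on $X\smallsetminus Q$.

The special fibre is an extension of $F$ by $T'[-1]$, where $T'(-2)=\sigma_*(T(-H))$. The sheaf $T'(-2)$ is acyclic, and comparing Chern classes shows that its multiplicity is $\kappa$. The bundle $\sigma^*F(-2)$ contains $E(-H)_q(-\sum\Sigma_i)$, with quotient supported on $\bigcup\Sigma_i$. Outside $Q$ this subsheaf is isomorphic to $E(-3H)$. Since $T$ is pure,
$$
h^0(F\otimes T')=\dim\Hom(\sigma^*F(-2),T(-H))\le h^0(E\otimes T(2H))\le C .
$$
Lemma \ref{degeneration} gives the claim with $A=2C+20\kappa^2$.
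\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Take $\Lambda=36+36/\varepsilon$. For $n\ge\kappa a+\nu$ put $\delta_a(n)=\delta(a,n-\kappa a-\nu)$. Each $\delta_a(n)$ is the dimension of a component of $I_n$. By Proposition \ref{toP3},
\begin{equation}\label{window}
d_a\le\delta_a(n)\le d_a+8n .
\end{equation}
Put $r_a(n)=28\kappa+\delta_a(n-\kappa)-\delta_a(n)$. Lemma \ref{steps} gives
\begin{equation}\label{onestep}
r_a(n)\ge0,\qquad\delta_{a+1}(n)\le\delta_a(n)+A+r_a(n).
\end{equation}

Let $N$ be large and $k=\lfloor N/2\kappa\rfloor$. For $1\le a<k$, telescoping and \eqref{window} give
$$
\sum_{n=N+1}^{2N}r_a(n)=28\kappa N+\sum_{i=0}^{\kappa-1}\big(\delta_a(N-i)-\delta_a(2N-i)\big)\le36\kappa N .
$$
The sum of these over $a<k$ is at most $18N^2$. So all but at most $\varepsilon N$ integers $n\in(N,2N]$ satisfy
$$
\sum_{a<k}r_a(n)\le18N/\varepsilon .
$$

Fix such an $n$. By \eqref{window} and Proposition \ref{Ma}(i), for large $N$,
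$$
\delta_k(n)-\delta_1(n)\ge\Lambda\kappa k-C-d_1-16N\ge(\Lambda/2-17)N=N+18N/\varepsilon .
$$
Let $j$ be the number of indices $a\in[2,k]$ for which $\delta_a(n)$ exceeds all of $\delta_1(n),\dots,\delta_{a-1}(n)$. By \eqref{onestep}, the left side is at most $jA+18N/\varepsilon$. So $j\ge N/A\ge n/2A$, and $I_n$ has components of at least $n/2A$ different dimensions. Summing over dyadic intervals shows that the excluded values of $n$ have upper density at most $\varepsilon$.
\end{proof}

\section{Free rational curves. Proof of Proposition \ref{Ma}}\label{curves}

Write $Y=\PP^1\times S$ with $S=\PP^1\times\PP^1$. We view a bundle on $Y$ as a rational curve in a moduli space of bundles on $S$.

Recall that a map $u$ from $\PP^1$ to a smooth space $\mathcal C$ is {\it free} if $u^*T_{\mathcal C}$ is globally generated. Then $\Hom(\PP^1,\mathcal C)$ is smooth at $u$ of dimension $\deg u^*T_{\mathcal C}+\dim\mathcal C$, and evaluation at any point of $\PP^1$ is smooth at $u$. A general member of a dominant family of rational curves is free \cite[II.3]{K1}.

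Our $\mathcal C$ will be a quasi-separated algebraic space of finite type. The spaces of maps from flat proper families of curves to $\mathcal C$ are then algebraic and locally of finite type \cite[Theorem 1.2]{HR}, and these infinitesimal facts apply unchanged.

\subsection{The space $\mathcal C$}
By Proposition \ref{Fm} we can fix $m$ so that, with $\nu=c_2(F_m)$,
$$
\delta(F_m)-4\nu\ge\Lambda(2\nu+2).
$$
Let $Z\subset I_\nu$ be a component of dimension $\delta(F_m)$ through $F_m$. It is invariant under $PGL_4$. By Lemma \ref{J2} and semicontinuity, Proposition \ref{toY} applies to its general member.

Take one of the resulting bundles $E$. By Noetherian induction we can choose points $s_1,\dots,s_r\in S\smallsetminus\Gamma(E)$ such that no nonzero endomorphism of any $E|_{\{x\}\times S}$ vanishes at all the $s_i$.

Let $\mathcal M$ classify rank-2 bundles $G$ on $S$ with $c_1=0$ and $c_2=\nu+1$, together with bases of the fibres $G_{s_i}$, subject to two open conditions. First, no nonzero endomorphism of $G$ vanishes at all the $s_i$. Second, $G$ has jump at most 1 on a general line of each ruling. These objects have no automorphisms, so $\mathcal M$ is an algebraic space with a universal bundle.

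If $G$ is trivial on a general line of a ruling, then $H^2(\End G)=0$ by Serre duality. At such points $\mathcal M$ is smooth of dimension $-\chi(\End G)+4r=4\nu+4r$.

Let $\mathcal B$ parametrize the general data $(F,q_1,q_2,q_3)$ with $F\in Z$, together with trivializations of the corresponding $E$ along the lines $\PP^1\times\{s_i\}$. It is irreducible of dimension $\delta(F_m)+8+4r$, and it maps quasi-finitely to $\Hom(\PP^1,\mathcal M)$.

Take the closure of the image of $\mathcal B\times\PP^1$ in an open subspace of $\mathcal M$ of finite type containing it. Let $\mathcal C$ be a resolution of singularities of this closure. It exists because functorial resolution commutes with \'etale maps \cite[Theorem 3.36]{K2}. Let $\mathcal G$ be the universal bundle on $\mathcal C\times S$.

After shrinking $\mathcal B$, its curves lift to free curves on $\mathcal C$. Their degree $\lambda=\deg u^*T_{\mathcal C}$ satisfies $\lambda+\dim\mathcal C\ge\dim\mathcal B$. Since $\dim\mathcal C\le4\nu+4r$, we get
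\begin{equation}\label{lambda}
\lambda\ge\delta(F_m)-4\nu\ge\Lambda\kappa .
\end{equation}
Proposition \ref{toY}(ii) has the following consequence.

\smallskip
$(**)$ {\it There is a dense open subset of $\mathcal C$ such that, for any point of it and any curve $\Gamma\subset S$, some curve of $\mathcal B$ passes through that point and its bundle $E'$ has $\Gamma(E')\cap\Gamma$ finite.}

\subsection{Construction of $M_a$}
Each $M_a$ will be the set of free curves $u$ with $u^*\mathcal G$ tame in one irreducible component of $\Hom(\PP^1,\mathcal C)$, of degree $a\lambda$. For $M_1$ take the component containing $\mathcal B$.

Suppose $M_a$ has been constructed. Let $\phi:\mathcal P\to\PP^1\times\mathbb A^1$ be the blow-up of $(0,0)$. Its fibre over $0\in\mathbb A^1$ is $C_0\cup C_1$, where $C_1$ is the exceptional curve.

Map $C_0$ to $\mathcal C$ by a general $u\in M_a$, and put $E=u^*\mathcal G$. The point $u(0)$ is general. By $(**)$ we can map $C_1$ by a reparametrized curve of $\mathcal B$ through $u(0)$ whose bundle $E'$ has $\Gamma(E')\cap\Gamma(E)$ finite. Choose an irreducible family of such maps $\bar u:C_0\cup C_1\to\mathcal C$ which dominates $M_a$.

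Both components are free, so $H^1(\bar u^*T_{\mathcal C}\otimes\phi^*\OO(-1))=0$ and $H^1(\bar u^*T_{\mathcal C})=0$. Hence the space of maps from the fibres of $\mathcal P\to\mathbb A^1$ to $\mathcal C$ is smooth over $\mathbb A^1$ at $\bar u$, and the nearby maps from $\PP^1$ are free of degree $(a+1)\lambda$. The chosen family lies in a single component of this space. That component determines the component of $\Hom(\PP^1,\mathcal C)$ used to define $M_{a+1}$.

By smoothness, $\bar u$ extends to a map $\mathcal P_B\to\mathcal C$ over an \'etale neighbourhood $B$ of $0\in\mathbb A^1$. Pull back $\mathcal G$ to $\mathcal P_B\times S$, and let $\mathcal E$ be its derived direct image on $\PP^1\times B\times S$. On $(C_0\cup C_1)\times S$ there is an exact sequence
$$
0\to E'(-h_1)\to\bar u^*\mathcal G\to E\to0 .
$$
It gives a triangle $T[-1]\to\mathcal E_0\to E$, where $T=R^1pr_{S*}E'(-h_1)$ is supported on $\{0\}\times\Gamma(E')$. The sheaf $T(-H)$ is acyclic because $E'(-H)$ is.

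The bundle $E|_{\{0\}\times S}$ is a fibre of $E'$. So $h^0(E\otimes T(2H))$ depends only on a point of $\mathcal B\times\PP^1$, and it is bounded independently of $a$.

We check that $\mathcal E_t$ is tame for $t\ne0$, after shrinking $B$. Its determinant is trivial, since it is trivial on $S$ and on $\PP^1\times\{s_1\}$. The number $n_1$ is unchanged, while $n_2$ and $n_3$ add over the two components. The triangle shows that $\mathcal E_t(-H)$ is acyclic.

On the curve $(C_0\cup C_1)\times\{s\}$, the number $h^0(\bar u^*\mathcal G\otimes\phi^*\OO(-1))$ is at most the sum of the jumps of $E$ and $E'$ at $s$. This sum is 0 for general $s$ and at most 1 outside a finite set. By semicontinuity the same holds for the jumps of $\mathcal E_t$ on 1-lines.

A general fibre $E|_{\{x\}\times S}$ is trivial on a general line of each ruling and has no line of jump $\ge2$. By openness, so does a general fibre of $\mathcal E_t$. Each of the remaining fibres has finitely many lines of jump $\ge2$, by the definition of $\mathcal M$. Thus $\mathcal E_t$ is tame, and (ii) is proved.

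For (i), note that $\dim M_a\ge a\lambda$ and that $M_a\to\Hom(\PP^1,\mathcal M)$ is generically injective. Forgetting the trivializations along the $r$ lines has fibres of dimension $4r$. By \eqref{lambda}, $d_a\ge a\lambda-4r\ge\Lambda\kappa a-4r$. \qed

\section{Appendix: jumping lines of $F_m$}

\begin{proof}[Proof of Lemma \ref{J2}]
Every divisor in the Grassmannian meets every pencil of lines. So it is enough to find one pencil disjoint from $J_2(F_m)$.

Use affine coordinates $x_i$, fix $c\ne0$, and put $\Pi_i=\{x_i=c\}\subset Y$. Then $\Pi=p(\Pi_3)$ is a plane and $p^{-1}(\Pi)=\Pi_1\cup\Pi_2\cup\Pi_3$. The sections of $F_m|_\Pi$ are the invariant sections of $(f^*E_0)(H)$ on this union.

Let $s'$ be the restriction to $\Pi_3$ of the pullback of the section $s$ in \eqref{serre}. Its zero scheme is the reduced finite set $x_1^m=x_2^m=c^m$. The section $(x_1-c)(x_2-c)s'$ of $(f^*E_0)(H)|_{\Pi_3}$ is invariant under $(12)$ and extends by zero to $\Pi_1\cup\Pi_2$. The sum of its three translates defines a section $\zeta$ of $F_m|_\Pi$. With $\mu$ as in \eqref{mu},
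\begin{equation}\label{zeta}
\mu(p^*\zeta)=(x_1-c)(x_2-c)\,s'\quad\text{on }\Pi_3 .
\end{equation}
By \eqref{nosections}, $\zeta$ has finitely many zeros. We claim that it does not vanish to order $\ge2$ at any point $p(x_1,x_2,c)$.

(a) If $x_1,x_2\ne c$, this follows from \eqref{zeta}, since the zeros of $s'$ are simple.

(b) Let $x_1=c\ne x_2$; the case $x_2=c\ne x_1$ is symmetric. Here $\det\mu$ is a unit times $x_1-c$, so $p^*\zeta$ is a unit times $(\operatorname{adj}\mu)s'$. At the point, $\mu$ has rank 1 and its image is the $(+1)$-eigenspace of $(13)$. If $s'$ vanishes there, its two components have independent linear parts, and $p^*\zeta$ has order 1. Otherwise $s'$ spans the $(-1)$-eigenspace, because $s=(0,-g_1^2,0)$ on $D_2$. Then $\zeta$ does not vanish.

(c) Let $x_1=x_2=c$, and use the local coordinates $y_i=x_i-c$. The maximal ideal on $\Pi$ is generated by $y_1+y_2$ and $y_1y_2$. If $\zeta$ had order $\ge2$, the left side of \eqref{zeta} would have order $\ge4$ along the curve $y_1+y_2=0$. The right side has order 3 there. This proves the claim.

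It follows that, for a general point $o\in\Pi$, every line $l\subset\Pi$ through $o$ meets the zero scheme of $\zeta$ in length $k\le1$. Then $F_m|_l$ is an extension of $\OO(-k)$ by $\OO(k)$, so its jump is $k\le1$.
\end{proof}

\end{document}
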